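\documentclass[a4paper,12pt]{amsart}

\usepackage[a4paper, hmargin=3cm, vmargin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\h}{\operatorname{H}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SU}{\operatorname{SU}}
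\newcommand{\U}{\operatorname{U}}
\newcommand{\Str}{\operatorname{Str}}
\newcommand{\ad}{{\mathrm{ad}}}
\newcommand{\sco}{{\mathrm{sc}}}

\title{Exceptional groups, maximal tori and $R$-equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Voskresenski\u{\i}'s question whether the group $G(k)/R$ of $R$-equivalence classes of a reductive group is abelian. First, we show that over any infinite field the exponent of $G(k)/R$ divides $6$ in types $E_6$ and $E_7$, and divides $30$ in type $E_8$. There is no assumption on the Tits index or on the Tits algebras.

We deduce a positive answer for every simple group over a field without extensions of odd degree. Over an arbitrary infinite field, a commutator in a simple group therefore becomes $R$-trivial in an extension of odd degree. In type $E_7$ it becomes $R$-trivial in extensions of coprime degrees. The question itself, over a general field, is not settled here.

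The proofs rest on a factorization of the power maps of a maximal torus through tori induced from dimension one or two.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over an infinite field $k$. Recall that $x \in G(k)$ is \emph{$R$-trivial} when there is a rational map from the affine line to $G$, defined at $0$ and $1$, which takes the values $1$ and $x$ at these points. Such elements form a normal subgroup $RG(k)$, and the quotient is written $G(k)/R$. This group is trivial when $G$ is a rational variety. For $G = \SL_1(A)$ it is the reduced Whitehead group $SK_1(A)$, which need not be trivial.

In 1977, Voskresenski\u{\i} asked whether $G(k)/R$ is always abelian. The problem is discussed in \cite{Gille} and \cite[\S 7]{CT}, and it is listed as a conjecture in \cite{ACP2}. The group $G(k)/R$ was computed for tori by Colliot-Th\'el\`ene and Sansuc \cite{CTS}, for adjoint classical groups by Merkurjev \cite{Mer}, and for special unitary groups and spinor groups of quadratic forms by Chernousov and Merkurjev \cite{CM1}, \cite{CM2}. It is abelian in all these cases. Scavia \cite{Sca} has shown that it can be non-abelian for unipotent groups over imperfect fields.

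Much less is known about exceptional groups over general fields. Alsaody, Chernousov and Pianzola, and independently Thakur, proved the $R$-triviality of the structure group of an Albert algebra \cite{ACP1}, \cite{Th2}, and that of groups of type $F_4$ given by the first Tits construction \cite{ACP2}, \cite{Th1}. Their arguments depend on Albert algebras. They do not apply to a general group of type $E_6$, or to anisotropic groups of type $E_7$ or $E_8$, and these are the groups which concern us most. Our first result holds for all of them.

\begin{thm} \label{thm-exponent}
Let $G$ be an absolutely almost simple group over an infinite field $k$, not of type $A$. Then the exponent of $G(k)/R$ divides the integer $e(G)$ given below, and so does the exponent of $T(k)/R$ for every maximal torus $T$ of $G$.
\[
\begin{array}{c|c|c|c|c}
\textnormal{type} & G_2 & B_n,\ C_n,\ {}^{1,2}D_n & {}^{3,6}D_4,\ F_4,\ E_6,\ E_7 & E_8 \\ \hline
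e(G) & 1 & 2 & 6 & 30
\end{array}
\]
\end{thm}

None of these integers is divisible by $4$, and a group of exponent $2$ is abelian. So only the primes $3$ and $5$ stand in the way of commutativity. For a prime $p$, consider the following condition on $k$:
\[ \Br(k')[p] = 0 \ \textnormal{ for every finite separable extension } k'/k \, . \tag{$B_p$} \]
When $p$ is not the characteristic, this says that $k$ has cohomological $p$-dimension at most $1$. It puts no restriction on the $2$-primary cohomology when $p$ is odd. Call a field \emph{$q$-special} when all its finite extensions have degree a power of the prime $q$. Such a field satisfies $(B_p)$ for all $p \ne q$.

\begin{thm} \label{thm-abelian}
Let $k$ be an infinite field satisfying $(B_3)$ and $(B_5)$, for example a $2$-special field. Then $G(k)/R$ is abelian in each of the following cases.
\begin{enumerate}
\item $G$ is absolutely almost simple.
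\item $G$ is semisimple, and simply connected or adjoint.
\item $G$ is reductive, with no factor of type $D_n$ for $n \ge 5$ odd.
\end{enumerate}
Condition $(B_5)$ is only needed when there is a factor of type $E_8$.
\end{thm}

\[ \star \star \star \]

Over an arbitrary infinite field, this gives an answer up to finite extensions of controlled degree. For $a, b \in G(k)$, let $d(a,b)$ be the greatest common divisor of the degrees of the finite extensions of $k$ over which $ab$ and $ba$ become $R$-equivalent.

\begin{thm} \label{thm-degrees}
Let $G$ be an absolutely almost simple group over an infinite field $k$, and let $a, b \in G(k)$.
\begin{enumerate}
\item The integer $d(a,b)$ is odd.
\item If $G$ has type $E_6$ or $E_8$, then $d(a,b)$ is a power of $3$.
\item If $G$ has type $E_7$, then $d(a,b) = 1$.
\end{enumerate}
\end{thm}

These results fall short of a complete answer to Voskresenski\u{\i}'s question, in three respects. We do not treat $E_6$ and $E_8$ over $3$-special fields. We do not treat all reductive groups with a factor of odd type $D$. Finally, we do not know whether $d(a,b) = 1$ forces $ab$ and $ba$ to be $R$-equivalent over $k$ itself. For a simple group, Theorem \ref{thm-exponent} shows what a counterexample must look like: it has to contain a class of order $3$ or $5$.

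\[ \star \star \star \]

Section \ref{sec-prelim} collects standard facts on $R$-equivalence. In Section \ref{sec-averaging} we describe a way of producing homomorphisms of tori whose values are $R$-trivial, and in Section \ref{sec-exponent} we apply it to root systems and prove Theorem \ref{thm-exponent}. Section \ref{sec-commutator} deals with commutators and contains the proof of Theorem \ref{thm-abelian}. The primes $3$ and $5$ are examined in Section \ref{sec-odd}, which ends with Theorem \ref{thm-degrees} and a consequence for zero-cycles.

\section{Notation \& Preliminaries} \label{sec-prelim}

Throughout, $k$ is an infinite field of any characteristic, and $\Gamma$ is its absolute Galois group. Reductive groups are connected. The material in this section is standard.

\subsection{$R$-equivalence}

Two points of $G(k)$ are $R$-equivalent when they lie in the same coset of $RG(k)$, that is, when they are joined by a rational curve as above. Any $k$-morphism of varieties between two groups preserves this relation, whether or not it is a homomorphism. The formation of $G(k)/R$ commutes with products, and for a finite separable extension $L/k$ we have
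\[ (R_{L/k} G)(k)/R = G(L)/R \, . \]

\begin{lem} \label{lem-tori-suffice}
If $G$ is reductive, every class in $G(k)/R$ has a representative in $T(k)$ for some maximal $k$-torus $T$ of $G$.
\end{lem}

\begin{proof}
The variety $G$ is unirational \cite[18.2]{Borel}. Choose a dominant morphism $f \colon V \to G$, with $V$ open in an affine space, and choose $v_0 \in V(k)$. The elements $f(v) f(v_0)^{-1}$, for $v \in V(k)$, are $R$-trivial and Zariski dense. So each coset of $RG(k)$ contains a regular semisimple element. The identity component of its centralizer is a maximal $k$-torus containing it.
\end{proof}

\subsection{Tori}

We identify $k$-tori with $\Gamma$-lattices by means of cocharacters. Induction of lattices then corresponds to Weil restriction. We use two theorems.

\begin{itemize}
\item (Voskresenski\u{\i} \cite[\S 4.9]{Vos}.) A torus $T$ of dimension at most $2$ is rational. In particular $T(k)/R = 1$.
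\item (Colliot-Th\'el\`ene and Sansuc \cite[Th\'eor\`eme 2]{CTS}.) If $T$ is split by the finite Galois extension $L/k$, there is a $k$-torus $S$, also split by $L$, such that $T(k)/R \cong \h^1(k, S)$.
\end{itemize}

\begin{lem} \label{lem-no-p-torsion}
If $k$ satisfies $(B_p)$, then $T(k)/R$ has no element of order $p$, for any torus $T$.
\end{lem}

\begin{proof}
Let $L$ and $S$ be as above, and let $\Delta$ be a Sylow $p$-subgroup of $\Gal(L/k)$. The $p$-primary part of $\h^1(k,S)$ injects into $\h^1(\Delta, S(L))$. We have $\h^1(\Delta, L^\times) = 0$ by Hilbert 90, and $\h^2(\Delta, L^\times) = 0$ by $(B_p)$. As $\Delta$ is a $p$-group, $L^\times$ is a cohomologically trivial $\Delta$-module. Its tensor product with a lattice is again cohomologically trivial \cite[Chap.~IX, \S 5]{Serre}, and $S(L)$ is such a tensor product.
\end{proof}

\subsection{Special fields}

For each prime $p$, the field $k$ has a $p$-special algebraic extension $k_p$ whose finite subextensions all have degree prime to $p$. One takes the fixed field of a Sylow $p$-subgroup of $\Gamma$, and then its perfect closure if $p$ is not the characteristic. Two points of $G(k)$ which are $R$-equivalent over $k_p$ are already so over a finite extension of degree prime to $p$.

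\subsection{A lemma on fibrations}

\begin{lem} \label{lem-fibration}
Let $1 \to N \to H \xrightarrow{\pi} P \to 1$ be an exact sequence of reductive groups. Suppose that $P(k)/R = 1$, and that $H(F) \to P(F)$ is surjective for every field extension $F/k$. Then $N(k)/R \to H(k)/R$ is an isomorphism.
\end{lem}

\begin{proof}
Taking $F = k(P)$, we find a section of $\pi$ over a dense open set. The set $P(k)$ is dense and its elements lift to $H(k)$, so we can translate this section. Thus, given $x \in H(k)$, there is a section $\sigma$ over an open set $V$ containing both $1$ and $\pi(x)$. Multiplying by $\sigma(1)^{-1} \in N(k)$, we arrange that $\sigma(1) = 1$.

Composing $\sigma$ with a rational curve from $1$ to $\pi(x)$, we see that $\sigma(\pi(x))$ is $R$-trivial. Since $x \in \sigma(\pi(x)) N(k)$, the map is surjective.

Next, $y \mapsto \sigma(\pi(y))^{-1} y$ is a morphism $\pi^{-1}(V) \to N$ which is the identity on $N$. It carries a rational curve in $H$ joining two points of $N(k)$ to a rational curve in $N$ joining the same points. So the map is injective.
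\end{proof}

\section{The averaging lemma} \label{sec-averaging}

Here is the plan for this section and the next. By Lemma \ref{lem-tori-suffice}, it is enough to bound the exponent of $T(k)/R$. The usual restriction and corestriction argument gives the degree of a splitting field of $T$, which in type $E_8$ can be $2^{14}\, 3^5\, 5^2\, 7$. That argument factors a power map through a torus induced from a split one. We only need a torus induced from a \emph{rational} one, and this leaves much more room. For example, it allows us to sum over pairs of opposite roots rather than over roots, which saves the factor of $2$ on which everything depends.

Let $\Lambda$ and $\Lambda'$ be $\Gamma$-lattices. By a \emph{small family} from $\Lambda$ to $\Lambda'$ we mean a collection of $\Z$-linear maps $f_i \colon \Lambda \to \Lambda'$, each of rank at most $2$, indexed by a finite $\Gamma$-set $I$, and such that
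\[ \gamma f_i \gamma^{-1} = f_{\gamma i} \qquad (\gamma \in \Gamma,\ i \in I) \, . \]
The sum $\sum_i f_i$ is then $\Gamma$-equivariant.

\begin{lem} \label{lem-averaging}
Let $T$ and $T'$ be tori with cocharacter lattices $\Lambda$ and $\Lambda'$. Let $f \colon T \to T'$ be the homomorphism defined by the sum of a small family. Then
\[ f(T(k)) \subset RT'(k) \, . \]
\end{lem}

\begin{proof}
Put $M_i = f_i(\Lambda)$, and form the external direct sum $M = \bigoplus_{i \in I} M_i$. An element $\gamma \in \Gamma$, acting on $\Lambda'$, carries $M_i$ onto $M_{\gamma i}$. This makes $M$ a $\Gamma$-lattice. The maps
\[ \Lambda \longrightarrow M, \quad x \mapsto (f_i(x))_i \, , \qquad\qquad M \longrightarrow \Lambda', \quad (m_i)_i \mapsto \sum_i m_i \]
are equivariant, and their composition is $\sum_i f_i$. So $f$ factors through the torus $T_M$ with cocharacter lattice $M$.

Choose a representative $i$ in each orbit of $\Gamma$ on $I$, and let $k_i$ be the fixed field of its stabilizer. The lattice $M$ is the direct sum of the lattices induced from these $M_i$. Therefore
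\[ T_M = \prod_i R_{k_i/k}(T_i) \, , \]
where $T_i$ is a $k_i$-torus of dimension at most $2$. It follows that $T_M(k)/R = \prod_i T_i(k_i)/R = 1$.
\end{proof}

Now let $G$ be absolutely almost simple of rank $r$, and let $T$ be a maximal torus, with root system $\Phi$ and Weyl group $W$. The cocharacter lattice $\Lambda$ of $T$ satisfies
\[ Q^\vee \subset \Lambda \subset P^\vee \, . \]
Here the coroot lattice $Q^\vee$ and the coweight lattice $P^\vee$ are the cocharacter lattices of the corresponding tori $T^\sco \subset G^\sco$ and $T^\ad \subset G^\ad$. The group $\Gamma$ acts on $E = \Lambda \otimes \Q$ through $\Aut(\Phi)$.

When $\Lambda_1$ and $\Lambda_2$ are two of these three lattices, we write $J(\Lambda_1, \Lambda_2)$ for the set of integers $m$ such that multiplication by $m$ is the sum of a small family from $\Lambda_1$ to $\Lambda_2$. It is an ideal of $\Z$, since we can take disjoint unions of families and change signs. Clearly
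\[ J(P^\vee, Q^\vee) \subset J(\Lambda, \Lambda) \, . \]
By Lemma \ref{lem-averaging}, every element of $J(\Lambda, \Lambda)$ kills $T(k)/R$.

All our families will be stable under conjugation by $W$. Since $W$ acts absolutely irreducibly on $E$, the sum of such a family is a scalar, and taking traces we find
\begin{equation} \label{eq-trace}
\sum_i f_i = \Big( \frac{1}{r} \sum_i \tr(f_i) \Big) \cdot \mathrm{id}_E \, .
\end{equation}

\section{The exponent} \label{sec-exponent}

We keep this notation, and describe four small families. The facts about root systems can be found in the tables of \cite{Bou}.

\subsection{Pairs of opposite roots}

Let $\Phi_0 \subset \Phi$ be the set of roots of a given length. For $\alpha \in \Phi_0$, put
\[ f_{\pm\alpha}(x) = \langle \alpha, x \rangle \, \alpha^\vee \, . \]
This map depends only on the pair $\{\alpha, -\alpha\}$. It sends $P^\vee$ to $Q^\vee$, and it has rank $1$ and trace $2$. The family, indexed by the pairs, is stable under $\Aut(\Phi)$. By \eqref{eq-trace},
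\[ |\Phi_0| / r \in J(P^\vee, Q^\vee) \, . \]
In the simply-laced case this is the Coxeter number, and the identity is the classical one for the Killing form. Taking the short roots in type $B_n$ and the long roots in types $C_n$ and $F_4$, we obtain the following elements of $J(P^\vee, Q^\vee)$:
\begin{equation} \label{eq-table}
\begin{array}{c|c|c|c|c|c}
B_n,\ C_n & D_n & F_4 & E_6 & E_7 & E_8 \\ \hline
2 & 2n-2 & 6 & 12 & 18 & 30
\end{array}
\end{equation}

\subsection{Coordinate axes in type $D_n$} \label{subsec-D}

Suppose that $G$ has type ${}^1D_n$ or ${}^2D_n$. We can choose the standard coordinates, with roots $\pm e_i \pm e_j$, so that $\Gamma$ permutes the vectors $\pm e_i$. (For $n=4$, this uses that $\Gamma$ fixes one of the three outer vertices of the Dynkin diagram.) The coordinates $x_i$ of an element of $P^\vee$ lie in $\frac12 \Z$, and $2e_i \in Q^\vee$. So the maps $x \mapsto 4 x_i e_i$ form a small family from $P^\vee$ to $Q^\vee$, with sum $4$. Combining this with \eqref{eq-table}, we have
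\begin{equation} \label{eq-D-even}
2 = \gcd(4, 2n-2) \in J(P^\vee, Q^\vee) \qquad \textnormal{for } n \textnormal{ even}.
\end{equation}

For $n$ odd, let $w_i$ be the map which fixes $e_i$ and changes the sign of every other $e_j$. It belongs to $W$, as $n-1$ is even, and so it preserves $\Lambda$. The maps $1 + w_i \colon x \mapsto 2x_i e_i$ form a small family from $\Lambda$ to itself. Thus
\begin{equation} \label{eq-D-odd}
2 \in J(\Lambda, \Lambda) \qquad \textnormal{for } n \textnormal{ odd}.
\end{equation}

\subsection{Minuscule coweights in type $E_7$}

Normalize the scalar product so that coroots have square length $2$. The $W$-orbit of the minuscule coweight consists of $56$ vectors $\varpi$, of square length $3/2$, which form $28$ opposite pairs. Put
\[ f_{\pm \varpi}(x) = 2 (\varpi, x) \, \varpi \, . \]
Recall that $2P^\vee \subset Q^\vee$. If $x \in P^\vee$, then $2(\varpi, x)$ is an integer, so $f_{\pm\varpi}(x) \in P^\vee$. If $x \in Q^\vee$, then $(\varpi, x)$ is an integer and $2\varpi \in Q^\vee$, so $f_{\pm\varpi}(x) \in Q^\vee$. These are the only two possibilities for $\Lambda$. Each map has rank $1$ and trace $3$, and the family is stable under $\Aut(\Phi) = W$. Its sum is $28 \cdot 3/7 = 12$, whence
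\begin{equation} \label{eq-E7}
6 = \gcd(18, 12) \in J(\Lambda, \Lambda) \, .
\end{equation}

\subsection{Subsystems of type $D_4$ in type $E_6$}

This is where maps of rank $2$ are used. The Weyl group of $D_4$ contains $-1$. So each subsystem of type $D_4$ in $\Phi$ determines an involution $w \in W$, which is $-1$ on the span of the subsystem and the identity on the orthogonal plane. These involutions form a conjugacy class of $45$ elements, the class $4A_1$ of \cite{Carter}. They correspond to the $45$ tritangent planes of a cubic surface.

The class is stable under $\Aut(\Phi) = W \times \{\pm 1\}$. Each map $1 + w$ preserves $\Lambda$, and has rank $2$ and trace $4$. The sum of this family is $45 \cdot 4/6 = 30$, whence
\begin{equation} \label{eq-E6}
6 = \gcd(12, 30) \in J(\Lambda, \Lambda) \, .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-exponent}]
We claim that $e(G) \in J(\Lambda, \Lambda)$ for every maximal torus $T$. In type $G_2$, the identity map is by itself a small family. In types $B_n$, $C_n$, ${}^{3,6}D_4$, $F_4$ and $E_8$, use \eqref{eq-table}. The remaining types are covered by \eqref{eq-D-even}, \eqref{eq-D-odd}, \eqref{eq-E7} and \eqref{eq-E6}.

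By Lemma \ref{lem-averaging}, we have $t^{e(G)} \in RT(k) \subset RG(k)$ for all $t \in T(k)$. Lemma \ref{lem-tori-suffice} now gives the statement about $G$.
\end{proof}

\begin{rmk}
Since $e(G)$ is not divisible by $4$, every square in $G(k)/R$ has odd order. So, over any infinite field, the quotient of $G(k)/R$ by the subgroup generated by the classes of odd order is an elementary abelian $2$-group.
\end{rmk}

\section{The commutator map} \label{sec-commutator}

A reductive group is not a direct product of simple groups and a torus, so Theorem \ref{thm-exponent} does not apply to it directly. We work with the commutator map of $G^\sco$ instead. It is unchanged when its arguments are multiplied by central elements, so it descends to a morphism
\[ c \colon G^\ad \times G^\ad \longrightarrow G^\sco \, . \]
Say that $G$ \emph{has trivial commutators} when $c(a,b) \in RG^\sco(k)$ for all $a, b \in G^\ad(k)$. This holds in particular when $G^\ad(k)/R = 1$.

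\begin{lem} \label{lem-reduction}
Let $G$ be reductive, and write $G^\sco = \prod_i R_{k_i/k}(G_i)$, where $G_i$ is absolutely almost simple over the finite separable extension $k_i$. If each $G_i$ has trivial commutators over $k_i$, then $G(k)/R$ is abelian.
\end{lem}

\begin{proof}
The map $c$ is compatible with products and Weil restrictions, so $G$ has trivial commutators. The commutator map of $G$ is the composition
\[ G \times G \longrightarrow G^\ad \times G^\ad \stackrel{c}{\longrightarrow} G^\sco \longrightarrow G \, , \]
so its values on $k$-points lie in $RG(k)$.
\end{proof}

We shall rely on the familiar identity, valid in any group:
\begin{equation} \label{eq-three-squares}
a b a^{-1} b^{-1} = a^2 \, (a^{-1} b)^2 \, (b^{-1})^2 \, .
\end{equation}

\begin{prop} \label{prop-minus-one}
Let $G$ be absolutely almost simple, of type $B_n$, $C_n$, $D_{2n}$, $G_2$, $F_4$, $E_7$ or $E_8$. Suppose that $k$ satisfies $(B_3)$, and also $(B_5)$ in type $E_8$. Then $G$ has trivial commutators.
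\end{prop}

\begin{proof}
In these types the centre of $G^\sco$ is killed by $2$, as a group scheme. So the squaring map of $G^\sco$ descends to a morphism $s \colon G^\ad \to G^\sco$. The identity \eqref{eq-three-squares} descends as well, and gives
\[ c(a,b) = s(a) \, s(a^{-1}b) \, s(b^{-1}) \, . \]
It suffices to show that $s(a)$ is $R$-trivial for all $a \in G^\ad(k)$. As $s$ preserves $R$-equivalence, Lemma \ref{lem-tori-suffice} lets us assume that $a \in T^\ad(k)$ for some maximal torus.

The restriction of $s$ to $T^\ad$ is the homomorphism $T^\ad \to T^\sco$ defined by multiplication by $2$ from $P^\vee$ to $Q^\vee$. By \eqref{eq-table} and \eqref{eq-D-even}, and trivially in type $G_2$, the ideal $J(P^\vee, Q^\vee)$ contains an integer $2m$, where
\[ m = \begin{cases}
1 & \textnormal{in types } B_n,\ C_n,\ {}^{1,2}D_{2n},\ G_2, \\
3 & \textnormal{in types } {}^{3,6}D_4,\ F_4, \\
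9 & \textnormal{in type } E_7, \\
15 & \textnormal{in type } E_8.
\end{cases} \]
Lemma \ref{lem-averaging} shows that $s(a)^m \in RT^\sco(k)$. By Lemma \ref{lem-no-p-torsion}, the group $T^\sco(k)/R$ has no $m$-torsion. So $s(a) \in RT^\sco(k)$.
\end{proof}

\begin{prop} \label{prop-E6}
Let $G$ be of type $E_6$, inner or outer, and suppose that $k$ satisfies $(B_3)$. Then $G$ has trivial commutators.
\end{prop}

\begin{proof}
Let $T$ be a maximal torus of $G^\sco$ or of $G^\ad$. The group $T(k)/R$ is killed by $6$ and has no $3$-torsion, so it is killed by $2$. Hence $G^\sco(k)/R$ and $G^\ad(k)/R$ are both killed by $2$, and in particular they are abelian.

Let $a, b \in G^\ad(k)$. They are $R$-equivalent to $a^3$ and $b^3$, so $c(a,b)$ is $R$-equivalent to $c(a^3, b^3)$. The centre of $G^\sco$ is killed by $3$, so $a^3$ and $b^3$ lift to $G^\sco(k)$. Thus $c(a^3, b^3)$ is the commutator of two elements of $G^\sco(k)$, and it is $R$-trivial.
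\end{proof}

In type $A$ no assumption on the field is needed. The argument for unitary groups is close in spirit to \cite{CM1}. It uses the following theorem of Merkurjev \cite[(17.26)]{KMRT}: if $B$ is a central simple algebra with an involution $\tau$ of the second kind, then
\begin{equation} \label{eq-merkurjev}
\{ \Nrd(u) : u \in B,\ \tau(u) u = 1 \} = \{ z \, \tau(z)^{-1} : z \in \Nrd(B^\times) \} \, .
\end{equation}

\begin{prop} \label{prop-A}
A group of type $A$ has trivial commutators.
\end{prop}

\begin{proof}
In the inner case, $G^\ad = \PGL_1(A)$ is open in a projective space, and $G^\ad(k)/R = 1$.

In the outer case, $G^\sco = \SU(B, \tau)$, where the centre $K$ of $B$ is a quadratic field extension of $k$. The elements of $G^\ad(k)$ are represented by similitudes, that is, by elements $g \in B^\times$ with $\mu(g) := \tau(g) g \in k^\times$. Put $P = R_{K/k}(\GL_1(B))$, and consider the group
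\[ H = \{ (y, u) \in P \times \U(B, \tau) : \Nrd(u) = \Nrd(y) \, \tau(\Nrd(y))^{-1} \} \, . \]
The first projection $H \to P$ has kernel $\SU(B,\tau)$. It is surjective on $F$-points for every $F/k$: this is \eqref{eq-merkurjev} when $K \otimes F$ is a field, and it is clear otherwise. By Lemma \ref{lem-fibration}, the map $\SU(B,\tau)(k)/R \to H(k)/R$ is injective.

Let $g$ be a similitude. The algebra $K[g]$ is commutative, and it is stable under $\tau$ because $\tau(g) = \mu(g) g^{-1}$. Put $y(t) = 1 + t(g-1)$. Then
\[ t \mapsto \big( y(t), \ y(t) \, \tau(y(t))^{-1} \big) \]
is a rational curve in $H$, defined at $0$ and $1$. It shows that $w(g) := (g, \mu(g)^{-1} g^2)$ lies in $RH(k)$. For two similitudes $g$ and $h$, the identity \eqref{eq-three-squares} gives
\[ w(g) \, w(g^{-1}h) \, w(h^{-1}) = (1, \ g h g^{-1} h^{-1}) \, . \]
So $ghg^{-1}h^{-1}$ is $R$-trivial in $H$, and therefore in $\SU(B,\tau)$.
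\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-abelian}]
The conditions $(B_p)$ pass to finite separable extensions. Case (3) follows from Lemma \ref{lem-reduction} and Propositions \ref{prop-minus-one}, \ref{prop-E6} and \ref{prop-A}.

For (1), only the type $D_n$ with $n \ge 5$ odd remains. There $G(k)/R$ is killed by $2$, by Theorem \ref{thm-exponent}, and so it is abelian.

In case (2), the group is a product of Weil restrictions of absolutely almost simple groups, and we apply (1).
\end{proof}

\section{The odd primes} \label{sec-odd}

Theorem \ref{thm-abelian} applies to $p$-special fields for $p \ne 3, 5$. It also applies for $p=5$ when there is no factor of type $E_8$. We treat two further cases, in which the tori no longer suffice and we use larger subgroups.

\begin{prop} \label{prop-E8-five}
Let $k$ be $5$-special, and let $G$ be of type $E_8$. Then $G(k)/R = 1$.
\end{prop}

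\begin{proof}
Let $T$ be a maximal torus. The group $\Gamma$ acts on $\Phi$ through a $5$-subgroup of $W$. A Sylow $5$-subgroup of $W$ has order $25$, so this subgroup lies in $W(\Psi)$ for some closed subsystem $\Psi$ of type $A_4 + A_4$. Let $H \supset T$ be the corresponding semisimple $k$-subgroup of $G$. By Lemma \ref{lem-tori-suffice}, it is enough to show that $H(k)/R = 1$.

The group $H$ is of inner type, so
\[ H = \big( \SL_1(D_1) \times \SL_1(D_2) \big) / C \, , \]
where $D_1$ and $D_2$ are central simple algebras of degree $5$, and $C \subset \mu_5 \times \mu_5$. The root lattice of $\Psi$ has discriminant $25$, so it has index $5$ in that of $\Phi$. The quotient is a subgroup of $\Z/5 \times \Z/5$, generated by a pair $(i,j)$, and $C$ is the kernel of the character $(i,j)$ of $\mu_5 \times \mu_5$. Neither $i$ nor $j$ is zero, because a weight of $A_4$ outside the root lattice does not have integral square length. Thus $C \cong \mu_5$ projects isomorphically onto each factor.

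The character $(i,j)$ or one of its non-zero multiples occurs in the Lie algebra of $G$, which is a representation defined over $k$. Its Tits algebra is therefore split \cite[\S 27]{KMRT}, which means that
\[ i [D_1] + j [D_2] = 0 \in \Br(k) \, . \]
So $D_1$ and $D_2$ have the same splitting fields. The group of reduced norms is generated by the norms from finite splitting fields, and we conclude that $D_1$ and $D_2$ have the same reduced norms over every extension $F/k$.

Now consider the exact sequence
\[ 1 \longrightarrow \SL_1(D_1) \longrightarrow H \longrightarrow \PGL_1(D_2) \longrightarrow 1 \, . \]
The map $\SL_1(D_2) \to H$ sends the centre of $\SL_1(D_2)$ to that of $\SL_1(D_1)$. Hence the obstruction to lifting the class of $d \in (D_2 \otimes F)^\times$ to $H(F)$ is a power of $\Nrd(d)$, viewed in
\[ \h^1(F, \SL_1(D_1)) = F^\times / \Nrd((D_1 \otimes F)^\times) \, . \]
This obstruction vanishes. Lemma \ref{lem-fibration} gives $H(k)/R \cong \SL_1(D_1)(k)/R$. By Wang's theorem \cite{Wang}, in an algebra of prime degree every element of reduced norm $1$ is a product of commutators, and these are $R$-trivial by Proposition \ref{prop-A}.
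\end{proof}

For the next case we quote the theorem of Alsaody--Chernousov--Pianzola and Thakur \cite{ACP1}, \cite{Th2}: for every Albert algebra $A$ over a field $k$, the structure group satisfies $\Str(A)(k)/R = 1$.

\begin{prop} \label{prop-E7-three}
Let $k$ be $3$-special, and let $G$ be adjoint of type $E_7$. Then $G(k)/R = 1$. In particular, $G$ has trivial commutators.
\end{prop}

\begin{proof}
Let $T$ be a maximal torus. The pro-$3$ group $\Gamma$ acts on the $56$ conjugates of the minuscule coweight, so it fixes one of them. This gives a cocharacter $\Gm \to G$ over $k$. It defines two opposite parabolic subgroups, with unipotent radicals $N^+$ and $N^-$ and common Levi subgroup $M$. Each $R$-equivalence class is dense, so it meets the open cell $N^- M N^+$. As $N^+$ and $N^-$ are affine spaces, the map $M(k)/R \to G(k)/R$ is surjective.

The centre of $M$ is $\Gm$, and $M/\Gm$ is adjoint of inner type $E_6$. Its Tits algebras are split, since the Lie algebra of $N^+$ is a $27$-dimensional minuscule representation defined over $k$. By the classification \cite{Tits}, we have $M/\Gm \cong \Str(A)/\Gm$ for some Albert algebra $A$. The theorem just quoted, together with Hilbert 90, gives $(M/\Gm)(k)/R = 1$. Lemma \ref{lem-fibration} then gives $M(k)/R \cong \Gm(k)/R = 1$.
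\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-degrees}]
If $G(k_p)/R$ is abelian, then $ab$ and $ba$ are $R$-equivalent over a finite extension of degree prime to $p$, and so $p$ does not divide $d(a,b)$.

For $p \ne 3, 5$, this group is abelian by Theorem \ref{thm-abelian}, and (1) follows. For $p = 5$, it is abelian by the same theorem outside of type $E_8$, and by Proposition \ref{prop-E8-five} in type $E_8$. This gives (2). For $p = 3$ and type $E_7$, it is abelian by Proposition \ref{prop-E7-three} and Lemma \ref{lem-reduction}. This gives (3).
\end{proof}

\begin{coro}
Let $G$ be a group of type $E_7$ over an infinite field $k$, and let $X$ be a proper variety containing $G$ as an open subset. Then the points $ab$ and $ba$ are rationally equivalent on $X$, for all $a, b \in G(k)$. In types $E_6$ and $E_8$, the class $[ab] - [ba] \in \operatorname{CH}_0(X)$ is killed by a power of $3$.
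\end{coro}

\begin{proof}
Suppose that $ab$ and $ba$ are $R$-equivalent over the finite extension $L/k$. The rational curve joining them extends to a morphism $\mathbb{P}^1_L \to X_L$, so $[ab] - [ba]$ vanishes in $\operatorname{CH}_0(X_L)$. Pushing forward, we see that $[L:k]$ kills this class in $\operatorname{CH}_0(X)$. Therefore $d(a,b)$ kills it, and we apply Theorem \ref{thm-degrees}.
\end{proof}

\end{document}
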